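\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Net}{Net}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\jump}{jump}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sE}{\mathsf{E}}

\begin{document}
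\title{Self-similar $p$-energy forms on fractals without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a self-similar set of finite type which stays connected when its boundary is removed carries a regular self-similar $p$-energy form for every $p\in(1,\infty)$, once the iterated function system is replaced by a high iterate. In particular it carries a self-similar diffusion. Neither symmetry nor finite ramification is assumed. For such sets generated by a pattern of subcubes of a cube, we also obtain volume doubling, a $(p,p)$-Poincar\'e inequality and a capacity upper bound. These give sub-Gaussian heat kernel estimates and a Bourgain--Brezis--Mironescu type description of the Sobolev space.
\end{abstract}

\section{Introduction}
Divide $[0,1]^d$ into $L^d$ congruent cubes and let $F_i$ be the homothety onto the $i$-th one. A change of variables gives
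\[
\int_{[0,1]^d}|\nabla u|^p\,dx=\sum_i L^{p-d}\int_{[0,1]^d}|\nabla (u\circ F_i)|^p\,dx .
\]
A fractal $K=\bigcup_iF_i(K)$ has no gradient, and this identity turns into a problem: find weights $\rho_i>0$ and a non-degenerate local energy $\E$ on $K$ such that
\begin{equation}\label{e:ss}
\E(u)=\sum_i\rho_i\,\E(u\circ F_i).
\end{equation}
For $p=2$ a solution gives a Laplacian and a Brownian motion on $K$. For general $p$ it gives a Sobolev space.

If $K$ is finitely ramified, \eqref{e:ss} reduces to an eigenvalue problem for forms on a finite set \cite{Kig01,Lin90,Sab97,CGQ22}. For $p=2$, Hambly, Metz and Teplyaev \cite{HMT06} solved it without symmetry under a connectivity condition. Peirone \cite{Pei14} solved it on a general class of finitely ramified fractals after passing to an iterate of $\{F_i\}$, and showed in \cite{Pei19} that the original system may admit no solution for any weights. These are the closest precedents for our result.

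For infinitely ramified sets much less is known. The constructions on Sierpi\'nski carpets by Barlow and Bass \cite{BB89,BB99} and by Kusuoka and Zhou \cite{KZ92} use reflections to compare conductances in different directions. Symmetry also underlies the extensions to other carpets \cite{CQ24,CQW26} and to $p\ne2$ \cite{Shi24,Kig23,KO25,MS25,PI26}. The Laakso-type spaces of \cite{AES25} have a special replacement structure that allows exact computation. Cao and Qiu \cite{CQ21} found a carpet-like set on which equal weights fail. To our knowledge, existence was open even for $p=2$ and a planar carpet with a general pattern of holes. The same restriction limits the self-similar examples for Shimizu's theory \cite{Shi25}, which derives characterizations of Bourgain--Brezis--Mironescu (BBM) type from a Poincar\'e inequality and a capacity bound.

This paper solves \eqref{e:ss}, for all $p$ and without symmetry, on a large class of infinitely ramified sets. We treat the weights as unknowns. Each of finitely many boundary points is joined to an interior point by a strip of cells, and the weights along the strip are adjusted until its actual conductance equals one. All other cells form a poorly conducting background. We show that the resulting renormalization map preserves a compact convex set of boundary energies, and we take a fixed point.

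\subsection{Framework}
Let $S$ be a finite set and let $F_i\colon\R^d\to\R^d$, $i\in S$, be similitudes with a common ratio $\lambda\in(0,1)$. Rotations and reflections are allowed. Let $K$ be their attractor. For a word $w=i_1\cdots i_\ell$ put $F_w=F_{i_1}\circ\dots\circ F_{i_\ell}$ and $K_w=F_w(K)$. We call $K_w$ a \emph{cell of level $\ell$}.

\begin{defn}[cf.\ \cite{BG92}]
The set of \emph{neighbor maps} and the \emph{boundary} of $K$ are
\[
\N=\{F_w^{-1}\circ F_{w'}\mid |w|=|w'|,\ w\neq w',\ K_w\cap K_{w'}\neq\emptyset\},\qquad
\partial K=K\cap\bigcup_{h\in\N}h(K).
\]
\end{defn}

The following assumption is in force throughout.

\begin{assum}\label{a:main}
$K$ has at least two points, $\N$ is finite (\emph{finite type}), and $K\setminus\partial K$ is non-empty and connected.
\end{assum}

\begin{exmp}[Fractal cubes]\label{ex:cube}
Let $L\ge2$, $S\subset\{0,\dots,L-1\}^d$ and $F_i(y)=(y+i)/L$. We call $K$ a \emph{fractal cube}. Its neighbor maps are translations by vectors in $\{-1,0,1\}^d\setminus\{0\}$. So, if $\#K\ge2$, Assumption \ref{a:main} holds whenever $K\cap(0,1)^d$ is non-empty and connected.

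For instance, let $d\geq2$ and delete any family of grid cubes that are disjoint from each other and from the boundary of $[0,1]^d$. A segment between two points of $K\cap(0,1)^d$ can be rerouted along the boundaries of the holes it meets, so the assumption holds.
\end{exmp}

The next definition is \cite[Framework 1.2]{Shi25} for a compact space.

\begin{defn}\label{d:energy}
Let $p\in(1,\infty)$ and let $m$ be a Borel probability measure on $K$ with full support. A \emph{regular local $p$-energy} on $(K,m)$ consists of a subspace $\F\subset L^p(K,m)$ and finite Borel measures $\Gamma\langle u\rangle$, $u\in\F$, with total masses $\E(u)$, such that:
\begin{enumerate}[(E1)]
\item $\Gamma\langle\cdot\rangle(A)^{1/p}$ is a seminorm for each Borel set $A$, and $\E$ vanishes exactly on the constants.
\item If $u\in\F$ and $g\colon\R\to\R$ is $1$-Lipschitz, then $g(u)\in\F$ and $\E(g(u))\le\E(u)$.
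\item $\F$ is a reflexive Banach space under $\|\cdot\|_{L^p}+\E^{1/p}$.
\item $\F\cap C(K)$ is dense in $\F$ and in $C(K)$.
\item If $u,v\in\F\cap C(K)$ and $u-v$ is constant on an open set, then $\Gamma\langle u\rangle=\Gamma\langle v\rangle$ on that set.
\end{enumerate}
\end{defn}

\subsection{Main results}

\begin{thm}[Existence]\label{t:main}
Let $p\in(1,\infty)$. For all sufficiently large $n$ there are weights $\rho_w>0$, $w\in W\coloneqq S^n$, with $\vartheta\coloneqq\sum_w\rho_w>1$ and the following property. If $m$ is the self-similar probability measure with weights $\rho_w/\vartheta$, then there is a regular local $p$-energy on $(K,m)$ such that:
\begin{enumerate}[\upshape(a)]
\item For $u\in\F$ we have $u\circ F_w\in\F$ for all $w\in W$, and
\[
\E(u)=\sum_{w\in W}\rho_w\,\E(u\circ F_w).
\]
\item A function $u\in C(K)$ belongs to $\F$ if and only if $u\circ F_w\in\F$ for all $w\in W$.
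\item There is $C$ with $\int_K|u-u_K|^p\,dm\le C\E(u)$ for all $u\in\F$.
\end{enumerate}
If $p=2$, then $(\E,\F)$ is a strongly local regular Dirichlet form on $L^2(K,m)$ with energy measures $\Gamma\langle\cdot\rangle$.
\end{thm}

For $p=2$ the general theory \cite{FOT} therefore gives a self-similar $m$-symmetric diffusion on $K$. On fractal cubes we also control the energy on Euclidean balls.

\begin{thm}[Estimates on fractal cubes]\label{t:cube}
Let $K$ be a fractal cube satisfying Assumption \ref{a:main}. The weights in Theorem \ref{t:main} can be chosen so that the following hold for some $C\ge1$, all $y\in K$ and all $r>0$, where $\beta$ is defined by $L^{n\beta}=\vartheta$.
\begin{enumerate}[\upshape(a)]
\item $m(B(y,2r))\le Cm(B(y,r))$.
\item $\int_{B(y,r)}|u-u_{B(y,r)}|^p\,dm\le Cr^\beta\,\Gamma\langle u\rangle(B(y,Cr))$ for all $u\in\F$.
\item Some $\varphi\in\F\cap C(K)$ equals $1$ on $B(y,r)$, vanishes off $B(y,2r)$, and satisfies $\E(\varphi)\le Cr^{-\beta}m(B(y,r))$.
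\end{enumerate}
\end{thm}

\begin{cor}[Heat kernel estimates]\label{c:hk}
In Theorem \ref{t:cube} let $p=2$. The diffusion has a heat kernel $p_t$ with
\[
p_t(x,y)\le\frac{C}{m(B(x,t^{1/\beta}))}\exp\Bigl(-c\Bigl(\frac{|x-y|^\beta}{t}\Bigr)^{\frac1{\beta-1}}\Bigr),
\]
and $p_t(x,y)\ge c/m(B(x,t^{1/\beta}))$ whenever $|x-y|\le ct^{1/\beta}$.
\end{cor}

\begin{cor}[BBM type characterization]\label{c:bbm}
In Theorem \ref{t:cube}, the $L^p$-Besov critical exponent of $(K,m)$ is $\beta/p$, and $\F$ consists of those $u\in L^p(K,m)$ for which
\[
\sup_{r>0}r^{-\beta}\int_K\fint_{B(y,r)}|u(x)-u(y)|^p\,m(dx)\,m(dy)<\infty .
\]
For $u\in\F$, the lower and upper limits as $\theta\uparrow\beta/p$ of
\[
\Bigl(\frac\beta p-\theta\Bigr)\int_K\int_K\frac{|u(x)-u(y)|^p}{|x-y|^{p\theta}\,m(B(y,|x-y|))}\,m(dx)\,m(dy)
\]
are both comparable to $\E(u)$.
\end{cor}

\begin{rmk}
The weights we obtain are very unequal and depend on $p$ and on several choices. We claim no uniqueness, and $m$ is not the Hausdorff measure. The examples in \cite{Pei19,CQ21} show that, for self-similar sets in general, one can prescribe neither the iterated function system nor the weights. We do not know whether the connectedness of $K\setminus\partial K$ can be weakened to that of $K$.
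\end{rmk}

Section \ref{s:pre} provides boundary points, interpolation operators and a class of discrete energies. Section \ref{s:fix} is the core of the paper and produces the weights. Section \ref{s:limit} proves Theorem \ref{t:main}, and Section \ref{s:cube} proves Theorem \ref{t:cube} and its corollaries.

\begin{notation}
$B(y,r)$ is the open Euclidean ball in $K$, $u_A$ is the $m$-average of $u$ over a set $A$, and $\osc(u;A)=\sup_Au-\inf_Au$. For a word $w$ we write $u_w=u\circ F_w$. Restrictions of functions are usually not indicated. The constants $C,c$ may change from line to line.
\end{notation}

\section{Preliminary results}\label{s:pre}
We shall often use the following fact. For $y\in K$,
\begin{equation}\label{e:bdry}
\text{if $F_w(y)$ lies in another cell of level $|w|$, or in $\partial K$, then $y\in\partial K$.}
\end{equation}
The first case is the definition. In the second, $F_w(y)\in F_v^{-1}(K_{v'})$ for some $v\neq v'$ of equal length, so the first case applies to $F_{vw}(y)$.

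Hence $K\setminus\partial K$ is dense, and $K$ is connected. It is therefore locally connected \cite[Section 1.6]{Kig01}, so its open connected subset $K\setminus\partial K$ is path connected. Since $\partial K\ne K$, the identity is not in $\N$, and a cell meets at most $\#\N$ other cells of its level.

\begin{lem}\label{l:T}
There is a finite set $T\subset\partial K$ with $\#T\geq2$ such that:
\begin{enumerate}[\upshape(a)]
\item If $x\in T\cap K_w$, then $F_w^{-1}(x)\in T$.
\item If cells $K_{w_1},\dots,K_{w_j}$ of the same level have a common point, then so do the sets $F_{w_1}(T),\dots,F_{w_j}(T)$.
\end{enumerate}
Every point of $T$ has an eventually periodic address.
\end{lem}
\begin{proof}
Put $O(x)=\{F_w^{-1}(x)\mid x\in K_w\}$, where $w$ runs over all words, including the empty one. If $x$ has an eventually periodic address, then $O(x)$ is finite. Indeed, this address contributes finitely many points, and any other word contributes the image of one of them under a map in $\N$.

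Let $\emptyset\ne\mathcal H\subset\N$ be such that $K\cap\bigcap_{h\in\mathcal H}h(K)$ contains a point $y$. Take an address $\mathbf i$ of $y$ and addresses $\mathbf j^h$ of the points $h^{-1}(y)$. The maps
\[
h_\ell=F_{\mathbf i|\ell}^{-1}\circ h\circ F_{\mathbf j^h|\ell}
\]
belong to $\N$, so the tuple $(h_\ell)_{h\in\mathcal H}$ is the same for two indices $\ell<\ell'$. In all these addresses keep the first $\ell$ letters and repeat the next $\ell'-\ell$ periodically. The maps defined in the same way from the new addresses still lie in $\N$. So the new addresses represent a point $x_{\mathcal H}$ and the points $h^{-1}(x_{\mathcal H})$.

Let $T$ be the union of all the sets $O(x_{\mathcal H})$ and $O(h^{-1}(x_{\mathcal H}))$. It lies in $\partial K$ by \eqref{e:bdry}, and (a) is clear. For (b), use $F_{w_1}(x_{\mathcal H})$ with $\mathcal H=\{F_{w_1}^{-1}\circ F_{w_i}\mid i\geq2\}$. By (a), any address of a point of $T$ passes through only finitely many points, so it can be replaced by an eventually periodic one. Finally, if $T$ were a single point, then by (b) and connectedness all cells of each level would share a point, forcing $\diam K=0$.
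\end{proof}

We call the points of $T$ \emph{terminals}, and fix $x_0\in T$. Only (a) and (b) are used in Sections \ref{s:pre}--\ref{s:limit}, so $T$ may be replaced by any larger finite subset of $\partial K$ satisfying (a). Put $T^{(\ell)}=\bigcup_{|w|=\ell}F_w(T)$.

\begin{lem}\label{l:sep}
There is $c_0\in(0,1)$ such that, for each level $\ell$:
\begin{enumerate}[\upshape(a)]
\item Disjoint cells are at distance at least $c_0\lambda^\ell$.
\item The cells at distance less than $c_0\lambda^\ell$ from a given point of $K$ have a common point.
\item A point of $T^{(\ell)}$ is at distance at least $c_0\lambda^\ell$ from the other points of $T^{(\ell)}$ and from the cells not containing it.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows by induction on $\ell$. If the parents of the two cells are disjoint, use the induction hypothesis. Otherwise there are only finitely many configurations up to similarity. Given (a), parts (b) and (c) concern only cells meeting one fixed cell. Again there are finitely many configurations, and the claims follow by compactness after decreasing $c_0$.
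\end{proof}

\begin{lem}\label{l:Q}
There are $C_0,\delta>0$ and linear maps $Q^{(\ell)}\colon\R^{T^{(\ell)}}\to C(K)$, $\ell\ge0$, with the following property. For $|w|=\ell$, the function $(Q^{(\ell)}f)_w$ takes values in $[\min_Tf_w,\max_Tf_w]$, has Lipschitz constant at most $C_0\osc(f_w;T)$, and is constant on $B(x,\delta)$ for each $x\in T$.
\end{lem}
\begin{proof}
Let $\sigma$ run over the non-empty sets of words of length $\ell$ whose cells have a common point. Choose $z_\sigma\in\bigcap_{w\in\sigma}F_w(T)$, and put
\[
a_\sigma=\min\Bigl\{1,\ \lambda^{-\ell}\dist\Bigl(\cdot,\bigcup_{w\notin\sigma}K_w\Bigr)\Bigr\},\qquad g_\sigma=a_\sigma\Big/\sum_{\sigma'}a_{\sigma'} .
\]
The denominator is at least $c_0$ by Lemma \ref{l:sep}(b). On $K_w$ only the $g_\sigma$ with $w\in\sigma$ can be non-zero. There are at most $2^{\#\N}$ of them, and they are $C\lambda^{-\ell}$-Lipschitz there.

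Let $\delta=c_0/4$. By Lemma \ref{l:sep}(c), the balls $B(z,2\delta\lambda^\ell)$, $z\in T^{(\ell)}$, are disjoint, and each meets only cells containing its center. On such a ball replace $g_\sigma$ by $\zeta g_\sigma(z)+(1-\zeta)g_\sigma$, where $\zeta=\min\{1,2-|\cdot-z|/(\delta\lambda^\ell)\}$. The new partition of unity has the same properties and is constant on each $B(z,\delta\lambda^\ell)$. Set $Q^{(\ell)}f=\sum_\sigma f(z_\sigma)g_\sigma$.
\end{proof}

Fix a compact set $D\supset K$. The choice $D=K$ suffices until Section \ref{s:cube}. For $n\in\mathbb N$ put
\[
W=S^n,\qquad \varepsilon=\lambda^n\diam D,\qquad V_k=T^{(nk)},\qquad V_*=\bigcup_{k\ge0}V_k .
\]
The sets $V_k$ increase by Lemma \ref{l:T}(a). We always take $n$ so large that $C_0\varepsilon\le1/64$.

Write $Q_k=Q^{(nk)}$. For $f\colon V_k\to\R$ consider the sequence $f_j=Q_jQ_{j-1}\cdots Q_kf$, $j\geq k$. Let $o_j$ be the largest oscillation of $f_j$ on a cell $K_w$ with $w\in W^{j+1}$. Lemma \ref{l:Q} gives $o_{j+1}\le o_j/2$ and $\|f_{j+1}-f_j\|_\infty\le o_j$. So the $f_j$ converge uniformly to a function $I_kf\in C(K)$.

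The map $I_k$ is linear and $I_kf=I_{k+1}(Q_kf)$. For $w\in W^k$, the values of $(I_kf)_w$ lie in $[\min_Tf_w,\max_Tf_w]$. Define
\[
\Phi_j=\{(I_{k+j}f)_w\mid k\ge0,\ w\in W^k,\ |f|\le1\},\qquad\Phi=\Phi_0 .
\]
For $w\in W^k$ we then have
\begin{equation}\label{e:I}
(I_kf)_w=f_w(x_0)+\osc(f_w;T)\,\varphi\quad\text{for some }\varphi\in\Phi .
\end{equation}
By an \emph{interpolation} we mean a linear map $J\colon\R^{V_1}\to C(K)$ which satisfies \eqref{e:I} in place of $I_1$.

\begin{lem}\label{l:refine}
Each $\varphi\in\Phi$ equals $JG$ for some interpolation $J$ and some $2C_0$-Lipschitz function $G\colon K\to[-1,1]$ that is constant on each $B(x,\delta)$, $x\in T$.
\end{lem}
\begin{proof}
If $\varphi=(I_kf)_w$, take $G=(Q_kf)_w$ and $Jg=(I_{k+1}\tilde g)_w$. Here $\tilde g=g\circ F_w^{-1}$ on $F_w(V_1)$ and $\tilde g=0$ elsewhere.
\end{proof}

Next we introduce the energies to be renormalized. Let $Y$ be a finite set. A \emph{graph energy} on $Y$ is a functional $\sum_{y,z\in Y}c_{yz}|u(z)-u(y)|^p$ with $c_{yz}\ge0$. The \emph{trace} of a functional on a subset is obtained by minimizing over all extensions. Let $\Net(Y)$ be the closure, under locally uniform convergence on $\R^Y$, of the set of traces on $Y$ of graph energies on finite sets containing $Y$.

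If $E\in\Net(Y)$, then $E^{1/p}$ is a seminorm that vanishes on constants and does not increase under truncation. Minimizing extensions of $u$ can thus be taken with values in $[\min u,\max u]$, so taking traces is a continuous operation. The classes $\Net(\cdot)$ are stable under traces, under enlarging $Y$, and under non-negative linear combinations. For the last claim, take the additional vertices of the summands to be disjoint.

The next lemma is a discrete form of a classical inequality for equilibrium potentials; compare \cite{Maz11,EB26}.

\begin{lem}\label{l:mazya}
Let $E\in\Net(Y)$ and let $P,P'\subset Y$ be disjoint. There is a minimizer $f\colon Y\to[0,1]$ of $E$, subject to $f|_P=1$ and $f|_{P'}=0$, such that $E(fg)\le C_pE(g)$ for every $g$ that vanishes on $P$ or on $P'$. The constant $C_p$ depends only on $p$.
\end{lem}
\begin{proof}
The statement passes to traces, by extending $g$ optimally. It passes to limits, by taking a convergent subsequence of minimizers. So let $E$ be a graph energy, and write $\nabla u=u(z)-u(y)$ for the pair $(y,z)$. Replacing $f$ by $1-f$, we may assume $g|_{P'}=0$.

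Put $\zeta=(1-f)|g|^p$. For $t>0$ the function $\min\{f+t\zeta,1\}$ is admissible, so $E(f+t\zeta)\ge E(f)$. Hence $\sum c_{yz}|\nabla f|^{p-2}\nabla f\,\nabla\zeta\ge0$. Since $\nabla\zeta=-|g(y)|^p\nabla f+(1-f(z))\nabla|g|^p$ and $|\nabla f|\le1$, we get
\[
\sum c_{yz}|g(y)\nabla f|^p\le p\sum c_{yz}\bigl(|g(y)\nabla f|+|\nabla g|\bigr)^{p-1}|\nabla g| .
\]
By Young's inequality the left side is at most $C_pE(g)$. Now use $\nabla(fg)=g(y)\nabla f+f(z)\nabla g$.
\end{proof}

\section{A fixed point of the renormalization}\label{s:fix}
For $N\ge1$ put
\[
Y_N=\partial K\cap V_N,\qquad Z_N=\bigcup_{w\in W}F_w(Y_N).
\]
Then $T\subset Y_N\subset Z_N$ by \eqref{e:bdry}. For a function $u$ on $Z_N$ and $w\in W$, we abbreviate $u(w)=u(F_w(x_0))$. Given $H\ge1$, we consider the following conditions on $E\in\Net(Y_N)$, for all $u\colon Y_N\to\R$:
\begin{align}
|u(x)-u(y)|^p&\le HE(u)&&(x,y\in T),\tag{G1}\label{G1}\\
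E(\varphi u)&\le H\bigl(E(u)+|u(x_0)|^p\bigr)&&(\varphi\in\Phi).\tag{G2}\label{G2}
\end{align}
Condition \eqref{G2} is a boundary version of the cutoff Sobolev inequality of \cite{BB04}. The essential point is that both conditions are \emph{convex} in $E$. They are so because $\Phi$ does not depend on $E$.

In Subsections \ref{ss:w} and \ref{ss:inv}, constants denoted by $C$ do not depend on $H$, $n$, $N$ or $E$. We choose $n$ large depending on $H$. In particular we assume
\begin{equation}\label{e:small}
H^2\varepsilon^p\le1 .
\end{equation}

\subsection{Choice of the weights}\label{ss:w}
We first fix some objects that do not depend on $n$.

Take $o\in K\setminus\partial K$ and a continuum $\Sigma\subset K\setminus\partial K$ containing $o$ and all the points $F_i(o)$, $i\in S$. For $x\in T$ choose an address $\mathbf i$ and put
\[
\Sigma_x=\{x\}\cup\bigcup_{j\ge0}F_{\mathbf i|j}(\Sigma).
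\]
This is a continuum containing $o$, and $\Sigma_x\cap\partial K=\{x\}$ by \eqref{e:bdry}. Choose $R>0$ such that the balls $B(x,5R)$, $x\in T$, are disjoint and $B(x,5R)\cap\Sigma_y=\emptyset$ for $y\ne x$. In particular, none of these balls contains $o$.

Splitting the union at a large index, write $\Sigma_x=\Sigma'_x\cup\Sigma''_x$. Here $\Sigma'_x\subset B(x,R)$ is a continuum containing $x$, and $\Sigma''_x\subset K\setminus\partial K$ is a continuum containing $o$. Choose $s>0$ with
\[
10s<\min\{R,\delta\}\qquad\text{and}\qquad B(x,10s)\cap\Sigma''_y=\emptyset\quad(x,y\in T).
\]
The compact set $A=\bigcup_x\Sigma_x\setminus\bigcup_xB(x,s)$ is disjoint from $\partial K$. Fix $\eta>0$ and a Lipschitz function $\xi\colon K\to[0,1]$ that equals $1$ within distance $\eta$ of $\partial K$ and $0$ within distance $\eta$ of $A$.

Now let $n$ be so large that $\varepsilon<\min\{s/2,\eta\}$. Two words of $W$ are \emph{adjacent} if their cells meet. A \emph{listing} of a subset of $W$ is an enumeration $w_1,w_2,\dots$ in which each word after the first is adjacent to an earlier one. Its \emph{profile} is the function on $W$ that equals $2^{-j}$ at $w_j$ and $0$ on unlisted words. The cells meeting a continuum can be listed starting from any one of them.

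Fix $\hat w\in W$ with $o\in K_{\hat w}$. We define the following functions on $W$.
\begin{itemize}
\item $\kappa'_x$ is the profile of a listing of the cells meeting $\Sigma'_x$, starting from a cell that contains $x$.
\item $\kappa''_x$ is the profile of a listing of the cells meeting $\Sigma''_x$, starting from $\hat w$. We put $\kappa_x=\kappa'_x+\kappa''_x$.
\item Let $W^\circ$ be the connected component of $\hat w$ in the graph of cells disjoint from $\partial K$. On $W^\circ$, let $b$ be the profile of a listing of $W^\circ$ starting from $\hat w$. Off $W^\circ$, let $b=2^{-\#W}$.
\end{itemize}
Note that $\sum_wb(w)\le2$.

\begin{lem}[Hardy inequalities]\label{l:hardy}
Let $n$ be large and let $E$ satisfy \eqref{G1}. For $u\colon Z_N\to\R$ and $a\in\{b,\kappa''_x\}$,
\begin{align*}
\sum_wa(w)|u(w)-u(\hat w)|^p&\le CH\sum_wa(w)E(u_w),\\
\sum_w\kappa'_x(w)|u(w)-u(x)|^p&\le CH\sum_w\kappa'_x(w)E(u_w).
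\end{align*}
\end{lem}
\begin{proof}
For adjacent words $w,w'$, the sets $F_w(T)$ and $F_{w'}(T)$ meet. So for any listing, \eqref{G1} gives
\begin{equation}\label{e:chain}
|u(w_j)-u(w_1)|\le2H^{1/p}\sum_{i\le j}E(u_{w_i})^{1/p}.
\end{equation}
Multiply by $2^{-j/p}$ and apply Young's inequality for convolution with the summable sequence $(2^{-j/p})$. This proves the claim for $\kappa''_x$, and for the part of $b$ on $W^\circ$. It also proves it for $\kappa'_x$, because there $x\in F_{w_1}(T)$.

It remains to treat the words outside $W^\circ$. Fix $n_1$ such that the cells of level $n_1$ meeting $\Sigma$ avoid $\partial K$, and let $v\in S^{n-n_1}$. The set $\bigcup_{j\le n-n_1}F_{v|j}(\Sigma)$ is connected and contains $o$ and $F_v(o)$. By \eqref{e:bdry}, every cell of level $n$ that meets it avoids $\partial K$. Hence the block $vS^{n_1}$ contains a word $w^*\in W^\circ$.

The block is connected and has bounded size. So $|u(w)-u(w^*)|^p\le CH\sum_{w'\in vS^{n_1}}E(u_{w'})$ for each $w$ in it. Since $b$ attains its minimum on all of $W\setminus W^\circ$, summing over the blocks finishes the proof.
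\end{proof}

Let $E$ satisfy \eqref{G2}, let $J$ be an interpolation, and let $G\colon K\to[-1,1]$ be $C$-Lipschitz. By \eqref{e:I} and \eqref{e:small}, for $v\colon Z_N\to\R$ and $w\in W$,
\begin{equation}\label{e:slow}
E\bigl((v\cdot JG)_w\bigr)\le CE(v_w)+CH\varepsilon^p|v(w)|^p .
\end{equation}
The last term may be omitted if $G$ is constant on $K_w$. The factor $\varepsilon^p$ will absorb all dependence on $H$. A similar gain from slowly varying cutoffs is used in \cite{AB15}.

For $x\in T$ define the plates
\[
P_x=Z_N\cap B(x,3s),\qquad P'_x=Z_N\setminus B(x,4R),
\]
and the cutoffs $\chi_x=I_1G$ and $\chi'_x=I_1G'$. Here $G$ and $G'$ are fixed Lipschitz functions with values in $[0,1]$. The function $G$ equals $1$ on $B(x,4s)$ and $0$ off $B(x,5s)$. The function $G'$ equals $0$ on $B(x,2R)$ and $1$ off $B(x,3R)$. Thus $(\chi_x,\chi'_x)$ equals $(1,0)$ on $P_x$ and $(0,1)$ on $P'_x$. For $t\ge0$ let
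\[
\capa_x(t)=\min\Bigl\{\sum_w\bigl(b(w)+t\kappa_x(w)\bigr)E(f_w)\Bigm| f|_{P_x}=1,\ f|_{P'_x}=0\Bigr\}.
\]

\begin{lem}\label{l:tune}
Let $n$ be large and let $E$ satisfy \eqref{G1} and \eqref{G2}. The equation $\capa_x(t)=1$ has a unique solution $t_x=t_x(E)$. It depends continuously on $E$, and $0<t_x\le\bar t\coloneqq2^{\#W}(2\#W)^pH$.
\end{lem}
\begin{proof}
Testing with $\chi_x$ and using \eqref{e:I} and \eqref{G2} gives $\capa_x(0)\le CH\varepsilon^p<1$. An admissible $f$ has $f(x)=1$ and $f(\hat w)=0$. Chaining as in \eqref{e:chain} through the cells meeting $\Sigma_x$ gives
\[
1\le(2\#W)^pH\sum_{\kappa_x(w)>0}E(f_w),
\]
so $\capa_x(t)\ge t/\bar t$. Being concave and unbounded, $\capa_x$ is strictly increasing. It is also jointly continuous in $(t,E)$. The claims follow.
\end{proof}

Call $w\in W$ \emph{high} if $\dist(F_w(D),T)\le s$. Every cell meeting a ball $B(x,s)$, $x\in T$, is high, and every high cell lies in some $B(x,2s)$. With $\tau=2+\bar t\,\#T$, define
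\begin{equation}\label{e:rho}
\rho_w=\rho_w(E)=\begin{cases}\tau&\text{if $w$ is high,}\\[2pt] b(w)+\sum_{x\in T}t_x\kappa_x(w)&\text{otherwise.}\end{cases}
\end{equation}
For every $w$ we have $b(w)+\sum_xt_x\kappa_x(w)\le\rho_w\le\tau$. Finally put
\[
\sE(u)=\sum_{w\in W}\rho_wE(u_w)\quad(u\colon Z_N\to\R),\qquad \mathcal RE=\text{the trace of $\sE$ on $Y_N$}.
\]
Then $\sE\in\Net(Z_N)$ and $\mathcal RE\in\Net(Y_N)$.

\subsection{Improvement of the constant}\label{ss:inv}

\begin{prop}\label{p:reset}
There is $H_*$ with the following property. For each $H\ge1$ there is $n_0$ such that, if $n\ge n_0$, $N\geq 1$ and $E\in\Net(Y_N)$ satisfies \eqref{G1} and \eqref{G2}, then $\mathcal RE$ satisfies \eqref{G1} and \eqref{G2} with $H_*$ in place of $H$.
\end{prop}
\begin{proof}
Fix $x\in T$. A cell that is contained neither in $B(x,3s)$ nor in the complement of $B(x,4R)$ is not high and lies in $B(x,5R)$. Its weight is therefore $b+t_x\kappa_x$. All other cells carry no energy for a function that is constant on each plate. Hence
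\begin{equation}\label{e:cap1}
\min\{\sE(f)\mid f|_{P_x}=1,\ f|_{P'_x}=0\}=\capa_x(t_x)=1 .
\end{equation}
Let $f_x$ be the minimizer given by Lemma \ref{l:mazya}.

\smallskip
\emph{Step 1: the resistance bound.} For $u\colon Z_N\to\R$ put
\[
\Delta=|u(x)-u(\hat w)|^p,\qquad u'=\chi_x\cdot(u-u(x)),\qquad u''=\chi'_x\cdot(u-u(\hat w)).
\]
The cells on which the function $G$ defining $\chi_x$ is non-constant lie in $B(x,6s)\setminus B(x,3s)$. They have weight $b+t_x\kappa'_x$. By \eqref{e:slow}, Lemma \ref{l:hardy} and \eqref{e:small},
\begin{align}
\sE(u')&\le C\sE(u)+CH\varepsilon^p\sum_w\bigl(b(w)+t_x\kappa'_x(w)\bigr)|u(w)-u(x)|^p\notag\\
&\le C\sE(u)+CH\varepsilon^p\bigl(H\sE(u)+\Delta\bigr)\le C\sE(u)+CH\varepsilon^p\Delta .\label{e:u1}
\end{align}
The cells on which $G'$ is non-constant lie in $B(x,4R)\setminus B(x,R)$. They have weight $b+t_x\kappa''_x$, and the same argument gives $\sE(u'')\le C\sE(u)$.

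The function $u-u'-u''$ equals $u(x)$ on $P_x$ and $u(\hat w)$ on $P'_x$. So \eqref{e:cap1} gives
\[
\Delta\le\sE(u-u'-u'')\le C\sE(u)+CH\varepsilon^p\Delta .
\]
For large $n$ the last term can be absorbed. Together with \eqref{e:u1}, this yields
\begin{equation}\label{e:res}
|u(x)-u(\hat w)|^p\le C\sE(u)\qquad\text{and}\qquad\sE(u')\le C\sE(u).
\end{equation}
Since $x\in T$ was arbitrary, $\mathcal RE$ satisfies \eqref{G1} with a constant $C$.

\smallskip
\emph{Step 2: multiplication by $f_x$.} We split $u$ into parts that vanish on one plate each, as in \cite{EB26}:
\[
u=u(x)+u'+\bigl(u-u(x)-u'\bigr).
\]
The second term vanishes on $P'_x$ and the third on $P_x$. By \eqref{e:cap1}, Lemma \ref{l:mazya} and \eqref{e:res},
\begin{equation}\label{e:fx}
\sE(f_xu)\le C\bigl(|u(x)|^p+\sE(u)\bigr)\le C\bigl(|u(x_0)|^p+\sE(u)\bigr).
\end{equation}

\emph{Step 3: multiplication by $\varphi\in\Phi$.} Write $\varphi=JG$ as in Lemma \ref{l:refine}, and define on $Z_N$
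\[
f=\sum_{x\in T}G(x)f_x,\qquad\tilde\varphi=J(\xi G)+f\cdot J(1-\xi).
\]
On a cell meeting $\partial K$ we have $\xi=1$. Hence $\tilde\varphi=\varphi$ on $Y_N$.

We claim that $\tilde\varphi=f$ on every cell with $\rho_w\ne b(w)$. If such a cell is high, it lies in some $B(x,2s)$. There $G=G(x)=f$, so $\tilde\varphi=G(x)\bigl(J\xi+J(1-\xi)\bigr)=f$. If it is not high, it meets $A$. Then $\xi=0$ on it, and again $\tilde\varphi=f$.

On the remaining cells we apply \eqref{e:slow} to $u\cdot J(\xi G)$ and to $fu\cdot J(1-\xi)$. Since $|f|\le\#T$, we obtain
\[
\sE(\tilde\varphi u)\le C\sE(fu)+C\sE(u)+CH\varepsilon^p\sum_wb(w)|u(w)|^p .
\]
By Lemma \ref{l:hardy}, the last sum is at most $C\bigl(H\sE(u)+|u(\hat w)|^p\bigr)$. So \eqref{e:small}, \eqref{e:res} and \eqref{e:fx} give
\[
\sE(\tilde\varphi u)\le C\bigl(\sE(u)+|u(x_0)|^p\bigr).
\]
Taking for $u$ the optimal extension of a function on $Y_N$ proves \eqref{G2} for $\mathcal RE$ with a constant $C$.
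\end{proof}

\subsection{Stationary weights}
From now on fix $H=\max\{H_*,4^p(\#T)^2\}$ and any $n\ge n_0$ for this $H$. Constants may now depend on $n$, but not on $N$ or on the level $k$ below. For weights $\rho$ and $w=w_1\cdots w_k\in W^k$, put $\rho_w=\rho_{w_1}\cdots\rho_{w_k}$. Define
\[
E_0(u)=\sum_{x,y\in T}|u(x)-u(y)|^p,\qquad E_k^\rho(u)=\sum_{w\in W^k}\rho_wE_0(u_w)\quad(u\colon V_k\to\R).
\]

\begin{lem}\label{l:fixed}
For each $N\ge1$ there is $E^N\in\Net(Y_N)$ satisfying \eqref{G1}, \eqref{G2} and $\mathcal RE^N=E^N$.
\end{lem}
\begin{proof}
Put $M=\tau\,\#W$. Let $\G$ be the set of $E\in\Net(Y_N)$ that satisfy \eqref{G1}, \eqref{G2} and
\begin{equation}\tag{G3}\label{G3}
E(\varphi)\le HM^j\qquad(j\ge0,\ \varphi\in\Phi_j).
\end{equation}
This set is closed and convex, and it contains $E_0$.

Choose $j$ so large that cells $K_w$, $w\in W^j$, containing distinct points of $Y_N$ are disjoint. Then every function $Y_N\to[-1,1]$ is the restriction of an element of $\Phi_j$. So the seminorms $E^{1/p}$, $E\in\G$, are uniformly bounded, and $\G$ is compact by the Arzel\`a--Ascoli theorem.

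The map $\mathcal R$ is continuous on $\G$ by Lemma \ref{l:tune}. It preserves \eqref{G1} and \eqref{G2} by Proposition \ref{p:reset}. Condition \eqref{G3} for $j=0$ follows from \eqref{G2}. For $j\ge1$ and $\varphi\in\Phi_j$ we have $\varphi_w\in\Phi_{j-1}$, so
\[
\mathcal RE(\varphi)\le\sum_w\rho_wE(\varphi_w)\le HM^j .
\]
Thus $\mathcal R(\G)\subset\G$, and Schauder's fixed point theorem applies.
\end{proof}

Let $\rho^N=\rho(E^N)$. These weights lie in $[2^{-\#W},\tau]$, so a subsequence converges to positive weights $\rho$. \emph{These are the weights in Theorem \ref{t:main}.} Write $E_k=E_k^\rho$.

High words have weight $\tau\geq2$, and every cell containing a terminal is high. In particular $\vartheta>1$. Lemma \ref{l:T}(a) also gives:
\begin{equation}\label{e:tau}
\text{for $z\in V_j$ and $k\ge j$ there is $w\in W^k$ with $z\in F_w(T)$ and $\rho_w\ge c_j\tau^{k}$.}
\end{equation}
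Here $c_j>0$ depends only on $j$.

\begin{prop}\label{p:discrete}
\begin{enumerate}[\upshape(a)]
\item $E_j(u)\le CE_k(u)$ for all $j\le k$ and all $u\colon V_k\to\R$.
\item For each $\varphi\in\Phi$ there is $\psi\colon V_*\to[-1,1]$ with $\psi=\varphi$ on $\partial K\cap V_*$ and $\sup_kE_k(\psi)\le C$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $v=I_ku$. Iterating the inequality $E^N(v)\le\sum_{w\in W}\rho^N_wE^N(v_w)$, and then using \eqref{e:I} and \eqref{G2}, we get $E^N(v)\le HE_k^{\rho^N}(u)$. Apply \eqref{G1} and let $N\to\infty$ along the subsequence. This gives $E_0(v)\le CE_k(u)$.

For $x\in T$ take $w$ as in \eqref{e:tau}. Then $|v(x)-u(x)|^p\le E_0(u_w)\le CE_k(u)$. Hence $E_0(u)\le CE_k(u)$. Applying this in each cell $K_w$, $w\in W^j$, proves (a).

(b) Write $Y_k=\partial K\cap V_k$ also for $k=0$. We claim that for $0\le k\le N$ and $u\colon Y_N\to\R$ there is $\tilde u\colon V_k\to\R$ with
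\[
\tilde u=u\ \text{ on }Y_k\qquad\text{and}\qquad E_k^{\rho^N}(\tilde u)\le(\#T)^2HE^N(u).
\]
For $k=0$ this is \eqref{G1}. For $k\ge1$, extend $u$ to $Z_N$ so that $\sum_w\rho_w^NE^N(u_w)=E^N(u)$, and apply the case $k-1$ to each $u_w$. By \eqref{e:bdry}, the resulting functions fit together on $V_k$ and agree with $u$ on $Y_k$. This proves the claim.

Apply the claim to $\varphi$, for which $E^N(\varphi)\le H$. Truncate, and let $N\to\infty$. We obtain $\psi^k\colon V_k\to[-1,1]$ with $\psi^k=\varphi$ on $Y_k$ and $E_k(\psi^k)\le C$. By (a), a pointwise subsequential limit of $(\psi^k)$ has the required properties.
\end{proof}

\section{Construction of the self-similar energy}\label{s:limit}
\subsection{The energy on $V_*$}
Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. Averaging as in \cite{KZ92}, define
\[
\F_*=\Bigl\{u\colon V_*\to\R\Bigm|\sup_kE_k(u)<\infty\Bigr\},\qquad\E(u)=\lim_{\ell\to\mathcal U}\frac1\ell\sum_{k<\ell}E_k(u).
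\]
Proposition \ref{p:discrete}(a) gives
\begin{equation}\label{e:wm}
\E(u)\le\sup_kE_k(u)\le C\E(u).
\end{equation}
Since $E_{k+1}(u)=\sum_{w\in W}\rho_wE_k(u_w)$, we have $u\in\F_*$ if and only if $u_w\in\F_*$ for all $w\in W$. In that case
\begin{equation}\label{e:ss2}
\E(u)=\sum_{w\in W^k}\rho_w\E(u_w)\qquad(k\ge1).
\end{equation}

Norm $\F_*$ by $\|u\|=(|u(x_0)|^p+\E(u))^{1/p}$. The graph underlying $E_k$ is connected. So point evaluations are continuous, and $\E$ vanishes only on constants. Completeness follows from \eqref{e:wm} and Fatou's lemma.

The norm is a pointwise limit of $\ell^p$-norms of linear images of $u$, so it satisfies Clarkson's inequalities. Hence $\F_*$ is reflexive, and bounded pointwise convergent sequences converge weakly. Clearly $1$-Lipschitz maps do not increase $\E$.

\subsection{Continuous functions}
The functions of Proposition \ref{p:discrete}(b) are not known to be continuous. We repair this by an approximation argument that needs no Harnack inequality. For bounded $u\colon V_*\to\R$ put
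\[
\osc_k(u)=\max_{w\in W^k}\osc(u_w;V_*),\qquad\jump(u)=\lim_{k\to\infty}\osc_k(u).
\]
Then $\jump$ is a seminorm. If $\jump(u)=0$, then $u$ extends continuously to $K$. Indeed, the cells of a given level that contain a point $y$ cover a neighborhood of $y$ which meets no other cell of that level, and Lemma \ref{l:T}(b) applies to them.

We use the following gluing procedure. Suppose that $v\in C(K)$ satisfies $v_w=c_w+a_w\varphi^w$ for $w\in W^k$, where $\varphi^w\in\Phi$. Let $\psi^w\in\F_*$ agree with $\varphi^w$ on $\partial K\cap V_*$. By \eqref{e:bdry}, there is a well-defined $\tilde v\in\F_*$ with $\tilde v_w=c_w+a_w\psi^w$, and $\tilde v=v$ on $\partial K\cap V_*$.

First apply this with $k=1$ to $v=\varphi\in\Phi$, using Lemma \ref{l:refine} and Proposition \ref{p:discrete}(b). Here $a_w\le2C_0\varepsilon\le1/32$. After truncation we obtain $\psi[\varphi]\in\F_*$ with
\[
\psi[\varphi]=\varphi\text{ on }\partial K\cap V_*,\qquad|\psi[\varphi]|\le1,\qquad\E(\psi[\varphi])\le C,\qquad\osc_1(\psi[\varphi])\le\tfrac1{16}.
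\]
Next, for $u\colon V_*\to\R$, apply it to $v=I_ku$, using \eqref{e:I} and the functions $\psi[\varphi^w]$. Call the result $A_ku$. It is a bounded element of $\F_*$, and $\E(A_ku)\le CE_k(u)$. If $u$ is bounded, then
\begin{equation}\label{e:Ak}
\|A_ku-u\|_\infty\le2\osc_k(u),\qquad\jump(A_ku)\le\tfrac1{16}\osc_k(u).
\end{equation}
Let $u\in\F_*$ and $z\in V_j$, and take $w$ as in \eqref{e:tau}. Then
\[
|A_ku(z)-u(z)|^p\le CE_0(u_w)\le Cc_j^{-1}\tau^{-k}\E(u).
\]
Therefore
\begin{equation}\label{e:weak}
A_ku\to u\quad\text{weakly in $\F_*$.}
\end{equation}

\begin{lem}\label{l:cont}
For every bounded $u\in\F_*$ and every $\gamma>0$ there is $\tilde u\in\F_*$ with
\[
\jump(\tilde u)=0,\qquad\|\tilde u-u\|\le\gamma,\qquad\|\tilde u-u\|_\infty\le5\jump(u).
\]
\end{lem}
\begin{proof}
We may assume $\jump(u)>0$. Then $\osc_k(u)\le2\jump(u)$ for large $k$. By \eqref{e:Ak}, \eqref{e:weak} and Mazur's lemma, some convex combination $u_1$ of the corresponding functions $A_ku$ satisfies
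\[
\|u_1-u\|\le\gamma/2,\qquad\|u_1-u\|_\infty\le4\jump(u),\qquad\jump(u_1)\le\jump(u)/8 .
\]
Repeat with $u_1$ and $\gamma/2$ in place of $u$ and $\gamma$, and so on. The resulting sequence converges both in $\F_*$ and uniformly. Its limit has the stated properties, since $4\sum_{j\ge0}8^{-j}<5$.
\end{proof}

By \eqref{e:weak}, bounded functions are dense in $\F_*$. By Lemma \ref{l:cont}, so are the continuous ones. Applying \eqref{e:Ak} and Lemma \ref{l:cont} to $A_kg$ for $g\in C(K)$ shows that the continuous elements of $\F_*$ are also dense in $C(K)$.

\subsection{Proof of Theorem \ref{t:main}}
Let $m$ be the self-similar measure with weights $\rho_w/\vartheta$. Some cell avoids $\partial K$, and almost every address contains the corresponding word. By \eqref{e:bdry}, $m(\partial K)=0$. Hence distinct cells of the same level overlap in null sets, and $m(K_w)=\vartheta^{-k}\rho_w$ for $w\in W^k$.

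For $u\in\F_*$ put $\Pi_ku=\sum_{w\in W^k}u_w(x_0)\mathbf 1_{K_w}$. By \eqref{e:wm} and \eqref{e:ss2},
\[
\|\Pi_{k+1}u-\Pi_ku\|_{L^p}^p\le C\sum_{w\in W^k}m(K_w)\E(u_w)=C\vartheta^{-k}\E(u).
\]
So $\Pi_ku$ converges in $L^p$ to a function $\iota u$, and $(\iota u)_w=\iota(u_w)$. Applying the same bound to $u_w$, we get
\begin{equation}\label{e:cellPI}
\int_{K_w}|\iota u-u_w(x)|^p\,dm\le Cm(K_w)\E(u_w)=C\vartheta^{-k}\rho_w\E(u_w)\qquad(w\in W^k,\ x\in T).
\end{equation}
Along the cells in \eqref{e:tau} we have $\E(u_w)\le\E(u)/\rho_w\to0$. So $u(z)$ is the limit of the averages of $\iota u$ over these cells. In particular $\iota$ is injective, and $\iota u$ has a continuous version exactly when $u$ is the restriction of a continuous function.

Identify $\F_*$ with $\F=\iota(\F_*)$. By \eqref{e:cellPI}, the norm $\|\cdot\|$ is equivalent to $\|\cdot\|_{L^p}+\E^{1/p}$. We have now proved (a), (b), (c) and (E2)--(E4).

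By \eqref{e:ss2}, there is a measure on $W^{\mathbb N}$ that gives the cylinder of $w$ the mass $\rho_w\E(u_w)$. Let $\Gamma\langle u\rangle$ be its image under the coding map $W^{\mathbb N}\to K$. The triangle inequality in (E1) holds on finite unions of cylinders, and hence on Borel sets by approximation. The preimage of an open set is a union of cylinders whose cells lie in that set, which gives (E5).

Finally let $p=2$. Then $\E$ satisfies the parallelogram law, so it is a regular Dirichlet form. If $v$ is constant near the support of $u$, then $\E(u_w,v_w)=0$ for all sufficiently long words $w$. By \eqref{e:ss2}, the form is strongly local.

For $u,g\in\F\cap C(K)$ and any pair of points $y,z$, we have
\[
\nabla u\,\nabla(ug)-\tfrac12\nabla(u^2)\,\nabla g=\tfrac12\bigl(g(y)+g(z)\bigr)(\nabla u)^2 .
\]
So $\E(u_w,u_wg_w)-\frac12\E(u_w^2,g_w)$ lies between $(\min_{K_w}g)\E(u_w)$ and $(\max_{K_w}g)\E(u_w)$. Summing over $W^k$ and letting $k\to\infty$ gives
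\[
\E(u,ug)-\tfrac12\E(u^2,g)=\int g\,d\Gamma\langle u\rangle .
\]
Thus $\Gamma\langle u\rangle$ is the energy measure of $u$. By density the same holds for all $u\in\F$.\qed

\section{Poincar\'e inequality and capacity bound on fractal cubes}\label{s:cube}
Let $K$ be a fractal cube satisfying Assumption \ref{a:main}. Identify $\N$ with a symmetric set of integer vectors, and $W$ with a subset of $\{0,\dots,\Lambda-1\}^d$, where $\Lambda=L^n$. We make three specific choices in the construction above.
\begin{itemize}
\item We take $D=[0,1]^d$.
\item Points with an eventually periodic address are rational. So we may enlarge $T$ to $\partial K\cap q^{-1}\mathbb Z^d$ for a suitable integer $q$. This set satisfies Lemma \ref{l:T}(a), by \eqref{e:bdry}.
\item We take $s<1/(2q)$ so small that $\dist(x,K+e)>2s$ whenever $e\in\N$ and $x\in T\setminus(K+e)$.
\end{itemize}

\begin{lem}\label{l:match}
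If $w,w'\in W^k$ and $K_w\cap K_{w'}\ne\emptyset$, then $\rho_w\le C\rho_{w'}$.
\end{lem}
\begin{proof}
Let $e_j\in\N\cup\{0\}$ be the translation vector of $F_{w_1\cdots w_j}^{-1}\circ F_{w'_1\cdots w'_j}$. Then $e_0=0$ and $e_j=\Lambda e_{j-1}+w'_j-w_j$. A coordinate of $e_{j-1}$ that equals $\pm1$ keeps its value in $e_j$. So $e_j\ne e_{j-1}$ for at most $d$ indices $j$. It suffices to show that the letters $a=w_j$ and $a'=w'_j$ have equal weights when $e_j=e_{j-1}=e$. This is trivial if $e=0$, so let $e\ne0$.

Then $K_a$ meets $K_{a'}+e$, so both $K_a$ and $K_{a'}$ meet $\partial K$. A cell that meets $\partial K$ lies outside $W^\circ$ and does not meet $A$. By \eqref{e:rho}, its weight is $\tau$ if it is high and $2^{-\#W}$ otherwise. By symmetry, it remains to show that $a'$ is high whenever $a$ is.

The cube $F_{a'}(D)+e$ is the image of $F_a(D)$ under the reflections in the hyperplanes $\{y_i=(1+e_i)/2\}$, taken over those $i$ with $e_i\ne0$. The cube $F_a(D)$ touches each of these hyperplanes. Suppose $\dist(F_a(D),x)\le s$ with $x\in T$. Since $2s<1/q$, the point $x$ lies in all these hyperplanes. Hence $\dist(F_{a'}(D),x-e)\le s$.

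Moreover $\dist(x,K+e)\le2s$, so $x\in K+e$. Thus $x-e\in\partial K\cap q^{-1}\mathbb Z^d=T$, and $a'$ is high.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cube}]
For $r>\diam K$ the claims follow from Theorem \ref{t:main}(c) and the choice $\varphi=1$. So let $r\le\diam K$, and let $k$ be minimal with $\Lambda^{-k}\diam K\le r/100$. Then $\vartheta^{-k}\asymp r^\beta$.

Choose $w^0\in W^k$ with $y\in K_{w^0}$. By Lemma \ref{l:sep}(a), there is a constant $j$ such that every cell of $W^k$ meeting $B(y,2r)$ has an ancestor, $j$ generations up, that meets the corresponding ancestor of $K_{w^0}$. If $k<j$, we use $K$ itself as the ancestor. Let $\mathcal W\subset W^k$ be the set of descendants of all cells of that generation which meet the ancestor of $K_{w^0}$.

The family $\mathcal W$ is connected and has bounded size. Its cells cover $B(y,2r)$ and lie in $B(y,Cr)$. By Lemma \ref{l:match}, $\rho_w\asymp\rho_{w^0}$ for $w\in\mathcal W$. Since $K_{w^0}\subset B(y,r)$, we obtain
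\[
m(B(y,r))\asymp m(B(y,2r))\asymp r^\beta\rho_{w^0}.
\]
This proves (a).

Adjacent cells share an image of a terminal, so \eqref{e:wm} gives
\[
|u_w(x_0)-u_{w^0}(x_0)|^p\le C\sum_{w'\in\mathcal W}\E(u_{w'})\qquad(w\in\mathcal W).
\]
Together with \eqref{e:cellPI}, this yields
\[
\int_{B(y,r)}|u-u_{w^0}(x_0)|^p\,dm\le Cr^\beta\sum_{w\in\mathcal W}\rho_w\E(u_w)\le Cr^\beta\,\Gamma\langle u\rangle(B(y,Cr)).
\]
This proves (b).

For (c), let $g=\min\{1,(2-|\cdot-y|/r)^+\}$. Then $\osc_k(g)\le1/100$ and $\E(A_kg)\le CE_k(g)\le C\rho_{w^0}$. By \eqref{e:Ak} and Lemma \ref{l:cont}, there is $\tilde g\in\F\cap C(K)$ with $\|\tilde g-g\|_\infty\le1/4$ and $\E(\tilde g)\le C\rho_{w^0}$. Take $\varphi=\min\{1,(2\tilde g-\frac12)^+\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:hk}]
Eriksson-Bique \cite[Theorem 1.1]{EB26} proves that these heat kernel bounds hold for every strongly local regular Dirichlet form satisfying volume doubling, the Poincar\'e inequality with exponent $\beta$, and the capacity upper bound with exponent $\beta$ and continuous cutoffs. These three hypotheses are Theorem \ref{t:cube}(a)--(c).
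\end{proof}

\begin{proof}[Proof of Corollary \ref{c:bbm}]
The conclusions are proved in \cite[Corollaries 1.13--1.15 and Theorems 3.4, 3.12, 4.6]{Shi25} for every regular local $p$-energy satisfying volume doubling, the $(p,p)$-Poincar\'e inequality and the capacity upper bound with scale function $r^\beta$. Theorem \ref{t:cube} verifies these hypotheses.
\end{proof}

\end{document}
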